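\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ssubset}{\subset\subset}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ov}{\overline}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title[Stein neighborhood bases]{A note on Stein neighborhood bases in $\mathbb{C}^{n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\ssubset\C^{n}$, $n\geq 2$, be a pseudoconvex domain with smooth boundary. If $\ov\Omega$ has a Stein neighborhood basis, then it has a strong one, formed by the sublevel sets of a single defining function. Moreover, this happens precisely when every holomorphic function which is smooth on $\ov\Omega$ is a uniform limit of functions holomorphic near $\ov\Omega$.
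\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\ssubset\C^{n}$ be a pseudoconvex domain whose boundary, $b\Omega$, is of class $C^{\infty}$. Its closure has a \emph{Stein neighborhood basis} if every neighborhood of $\ov\Omega$ contains a pseudoconvex one. It has a \emph{strong} Stein neighborhood basis if $\Omega$ has a smooth defining function $r$ such that
\begin{align}\label{E:strong}
\{r<\epsilon\}\ \text{is pseudoconvex for all sufficiently small}\ \epsilon>0.
\end{align}
The problem treated here is whether the first property implies the second.

Both may fail, as the worm domains of Diederich and Forn\ae ss show \cite{DF}. The first says nothing about the shape of the neighborhoods, whose thickness might vary arbitrarily along $b\Omega$. The second gives the uniformity needed for estimates. It was introduced by \c{S}ahuto\u{g}lu \cite{Sah}, who characterized it by a strict inequality in the null directions of the Levi form. Yum \cite{Yum} showed that it holds if and only if the Steinness index is finite, that is, some power of some defining function is strictly plurisubharmonic just outside $\ov\Omega$. Forn\ae ss and Herbig \cite{FH} had constructed such a function when $\Omega$ has a defining function which is plurisubharmonic on $b\Omega$.

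These results leave open whether \eqref{E:strong} is really the stronger condition. The two are equivalent for the worm domains \cite{Yum}; see \cite{BF1,AH} for related work on special classes of domains in $\C^{2}$. The difficulty is that a strict inequality has to be extracted from a sequence of neighborhoods about which nothing quantitative is known.

\medskip

We prove the equivalence for all smoothly bounded pseudoconvex domains. The given neighborhoods may even be many-sheeted.

\begin{theorem}\label{T:Main}
Let $\Omega\ssubset\C^{n}$ be a pseudoconvex domain with smooth boundary. Suppose that for each $\delta>0$ there are a Stein manifold $Z$ and a locally biholomorphic map from $Z$ into the $\delta$-neighborhood of $\ov\Omega$ which has a holomorphic section over some neighborhood of $\ov\Omega$. Then there are a smooth defining function $r$, a number $\eta>1$ and a neighborhood $U$ of $\ov\Omega$ such that $r^{\eta}$ is strictly plurisubharmonic on $U\setminus\ov\Omega$. In particular, \eqref{E:strong} holds.
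\end{theorem}

Allowing several sheets connects the theorem with approximation. Write $A^{\infty}(\Omega)$ for the holomorphic functions in $C^{\infty}(\ov\Omega)$, and $\cO(\ov\Omega)$ for the functions holomorphic near $\ov\Omega$.

\begin{corollary}\label{C:Main}
For a pseudoconvex domain $\Omega\ssubset\C^{n}$ with smooth boundary, the following are equivalent:
\begin{enumerate}
\item $\ov\Omega$ has a Stein neighborhood basis,
\item $\ov\Omega$ has a strong Stein neighborhood basis,
\item $H^{q}(\ov\Omega,\cO)=0$ for all $q\geq1$,
\item $\cO(\ov\Omega)$ is dense in $A^{\infty}(\Omega)$ in the $C^{\infty}$-topology,
\item each function in $A^{\infty}(\Omega)$ is a uniform limit on $\ov\Omega$ of functions in $\cO(\ov\Omega)$.
\end{enumerate}
If these hold for $\Omega$, they hold for every smoothly bounded pseudoconvex domain which is sufficiently close to $\Omega$ in the $C^{3}$-topology.
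\end{corollary}

Thus the Mergelyan property forces a strong Stein neighborhood basis in every dimension. We do not claim that (1) yields the approximation of holomorphic functions which are merely continuous on $\ov\Omega$.

The proof builds on the central idea of \cite{FH}. There a defining function is multiplied by $e^{\pm C\sigma}$, where $\sigma$ vanishes on the set on which an obstruction occurs. This removes the obstruction in the directions in which the complex Hessian of $\sigma$ is positive. In the remaining directions, positivity of the Levi form forces further derivatives to vanish. We apply this dichotomy to all functions vanishing on a minimal obstructing set, and we continue the induction over the rank of the Levi form to higher orders.

Several other ideas are borrowed. The reduction to directions tangent to the obstructing set is related to Sibony's Levi currents \cite{Sib} and to the Levi core of Dall'Ara and Mongodi \cite{DM}. The higher order induction follows Kol\'a\v{r}'s construction \cite{Kol} of Catlin's multitype \cite{Cat}. It needs a propagation result in the spirit of \cite{BF2}, which we derive with Berndtsson's complex Pr\'ekopa argument \cite{Ber}.

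In Section \ref{S:prelim} we express the obstruction to \eqref{E:strong} through a linear operator on $b\Omega$. Section \ref{S:mod} contains the modification along a minimal obstructing set. In Section \ref{S:leaves} we show that, near a suitable extreme point of this set, the remaining directions are tangent to complex manifolds having high order of contact with $b\Omega$. Moving along these manifolds produces the strict inequality, and hence Theorem \ref{T:Main}, in Section \ref{S:proof}. Corollary \ref{C:Main} is derived in Section \ref{S:cor}.

\section{Preliminaries and the boundary obstruction}\label{S:prelim}

Fix a smooth defining function $\rho$. For $X,Y\in\C^{n}$ and a possibly complex-valued function $f$, write
\begin{align*}
Xf=\sum X_{j}f_{z_{j}},\qquad \ov Xf=\sum\ov X_{j}f_{\ov z_{j}},\qquad
H_{f}(X,Y)=\sum f_{z_{j}\ov z_{k}}X_{j}\ov Y_{k},
\end{align*}
and $H_{f}(X)=H_{f}(X,X)$. The bracket $\langle\cdot,\cdot\rangle$ is the bilinear pairing of $(1,0)$-forms with vectors. Let $N=|\partial\rho|^{-2}(\rho_{\ov z_{1}},\dots,\rho_{\ov z_{n}})$, so that $N\rho=1$. For $p\in b\Omega$, let $T_{p}$ be the complex tangent space and $L\geq0$ the restriction of $H_{\rho}$ to it. A vector $V\in T_{p}$ is \emph{weak} if $L(V)=0$.

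For $V\in\C^{n}$ consider the vector field $\widetilde V=V-(V\rho)N$, and set
\begin{align*}
\alpha_{p}(V)=H_{\rho}(V,N)(p),\qquad
\ell_{p}(V)=\Re N\bigl(H_{\rho}(\widetilde V)\bigr)(p).
\end{align*}
Suppose $z$ is close to $b\Omega$, and $p$ is the nearest boundary point. Each $X\in\C^{n}$ equals $\widetilde V+(X\rho)N$ at $z$ for a unique $V\in T_{p}$. For bounded $X$ we have $X-V=O(|\rho|+|X\rho|)$, and Taylor's theorem gives, at $z$,
\begin{align}\label{E:Taylor}
H_{\rho}(X)=L(V)+\rho\,\ell_{p}(V)+2\Re\bigl(\ov{\alpha_{p}(V)}\,X\rho\bigr)+O\bigl(\rho^{2}+|X\rho|^{2}\bigr).
\end{align}
So the obstruction to \eqref{E:strong} is the sign of $\ell_{p}$ on weak vectors. We record $\alpha_{p}$ and $\ell_{p}$ in the real function
\begin{align*}
\mu(z)=\mu_{p}(z)=1-2\Re\alpha_{p}(z-p)-\ell_{p}(z-p).
\end{align*}
The next lemma is a variant of computations in \cite{BS} and \cite[Section 3]{FH}.

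\begin{lemma}\label{L:conormal}
Let $p\in b\Omega$, let $V\in T_{p}$ and $Y\in\C^{n}$ be bounded, and set $f=\mu_{p}\cdot Y\rho$. Then $\ov Vf$ and $H_{f}(V)$ are $O(L(V)^{1/2})$ at $p$, uniformly in $p$.
\end{lemma}

\begin{proof}
We compute at $p$ modulo $O(L(V)^{1/2})$, with $\alpha=\alpha_{p}(V)$ and $\ell=\ell_{p}(V)$. The Cauchy--Schwarz inequality for $L$ gives $H_{\rho}(X,V)\equiv\ov\alpha\,X\rho$ for bounded $X$. Hence $\ov Vf\equiv0$.

The function $\Lambda=H_{\rho}(\widetilde V)$ is non-negative on $b\Omega$, so its tangential gradient is $O(\Lambda^{1/2})$; see \cite[Section 4]{FH}. Thus $Y\Lambda\equiv\ell\,Y\rho$. On the other hand,
\begin{align*}
Y\Lambda=H_{Y\rho}(V)+H_{\rho}(Y\widetilde V,V)+H_{\rho}(V,\ov Y\widetilde V),
\end{align*}
where $\widetilde V$ is differentiated componentwise. From $\widetilde V\rho=0$ we get $\langle\partial\rho,Y\widetilde V\rangle=-VY\rho$ and $\langle\partial\rho,\ov Y\widetilde V\rangle=-H_{\rho}(V,Y)$. Therefore
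\begin{align*}
H_{Y\rho}(V)\equiv\ov\alpha\,VY\rho+(\ell+|\alpha|^{2})Y\rho,
\end{align*}
which says that $H_{f}(V)\equiv0$.
\end{proof}

For a function $f$ of $\lambda\in\C^{n}$, denote by $D_{i}f$, $\ov D_{i}f$ and $\Delta f$ the values at $\lambda=0$ of $f_{\lambda_{i}}$, $f_{\ov\lambda_{i}}$ and $\sum_{i}f_{\lambda_{i}\ov\lambda_{i}}$. Call $f$ \emph{flat} if $\Delta f=0$ and $\ov D_{i}f=0$ for all $i$. If $W$ is a flat map and $X_{i}=D_{i}W$, then
\begin{align}\label{E:chain}
D_{i}(F\circ W)=X_{i}F,\quad \ov D_{i}(F\circ W)=\ov X_{i}F,\quad
\Delta(F\circ W)=\sum H_{F}(X_{i}).
\end{align}
In particular, holomorphic functions of flat functions are flat.

A \emph{system} at $p\in b\Omega$ is a tuple $V=(V_{1},\dots,V_{n})$ of weak vectors at $p$ with $\sum|V_{i}|^{2}=1$. Given a system, we regard functions near $p$ as functions of $\lambda$ by substituting $p+\sum\lambda_{i}V_{i}$. Then $D_{i}$, $\ov D_{i}$ and $\Delta$ annihilate all functions which vanish on $b\Omega$. By Lemma \ref{L:conormal},
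\begin{align}\label{E:flat}
\mu\,\partial\rho\ \text{ is flat.}
\end{align}
For real $u$ we set $\nabla_{i}u=D_{i}(\mu u)$, $|\nabla u|^{2}=\sum|\nabla_{i}u|^{2}$ and
\begin{align*}
\cL u=\Delta(\mu u)=\sum_{i}\Bigl(H_{u}(V_{i})-2\Re\bigl(\ov{\alpha_{p}(V_{i})}\,V_{i}u\bigr)-\ell_{p}(V_{i})u\Bigr).
\end{align*}
The following criterion is essentially contained in \cite{Sah,Yum}.

\begin{lemma}\label{L:criterion}
Suppose $u>0$ is smooth and $\cL u<0$ for all systems. Then $r=\rho/u$ satisfies the conclusion of Theorem \ref{T:Main}.
\end{lemma}

\begin{proof}
Let $L'$, $\ell'$ and $\mu'$ be formed with $r$ in place of $\rho$. Since $\partial r=\partial\rho/u$ on $b\Omega$, \eqref{E:flat} shows that $\mu u/\mu'$ is flat. It is real, so its first derivatives vanish as well. Hence $-\sum\ell'_{p}(V_{i})=\Delta\mu'=\cL u/u<0$. Thus $\ell'$ is positive on non-zero weak vectors.

By compactness, $L'(V)+r\ell'(V)\geq cr|V|^{2}$ for all complex tangential $V$ when $r>0$ is small. Now use \eqref{E:Taylor} for $r$. The mixed term is bounded by $\frac c2r|V|^{2}+C|Xr|^{2}/r$. It follows that $H_{r}(X)+(\eta-1)|Xr|^{2}/r>0$ for $|X|=1$, if $\eta$ is large and $r>0$ is small.
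\end{proof}

\section{Modification along a minimal set}\label{S:mod}

Call a compact subset of $b\Omega$ \emph{good} if there is a smooth $u>0$ near it with $\cL u<0$ for all systems at its points. Otherwise call it \emph{bad}. By Lemma \ref{L:criterion}, we have to show that $b\Omega$ is good.

Until the end of Section \ref{S:proof} we assume that $b\Omega$ is bad. The set of all systems is compact, so a good set has a good neighborhood in $b\Omega$. Hence the intersection of a chain of bad sets is bad. By Zorn's lemma there is a bad set $\Sigma\neq\emptyset$ such that
\begin{align}\label{E:minimal}
\text{every proper compact subset of $\Sigma$ is good.}
\end{align}

Let $\mathcal I$ be the ideal of smooth real functions vanishing on $\Sigma$. For $p\in\Sigma$, let $\cC_{p}$ consist of the systems at $p$ for which $\Delta\sigma=0$ for all $\sigma\in\mathcal I$. The union $\cC$ of these sets is compact. Taking $\sigma^{2}$ for $\sigma$, we see that $D_{i}\sigma=0$ on $\cC$. In other words, \emph{for systems in $\cC$, the operators $D_{i}$, $\ov D_{i}$ and $\Delta$ may be applied to any identity which holds on $\Sigma$.}

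The next proposition says that only these systems matter. A \emph{majorant} at $p$ of a function $w$ on $\Sigma$ is a smooth function $w_{p}$ near $p$ with $w_{p}\geq w$ on $\Sigma$ and $w_{p}(p)=w(p)$.

\begin{proposition}\label{P:mod}
There is no continuous function $w>0$ on $\Sigma$ which has, at each $p\in\Sigma$, a majorant $w_{p}$ with $\cL w_{p}<0$ on $\cC_{p}$.
\end{proposition}

\begin{proof}
Suppose $w$ exists. We first smooth it by Richberg's method \cite{Ric}. For small $\epsilon_{p},t_{p}>0$, the function $u_{p}=w_{p}+\epsilon_{p}(|z-p|^{2}-t_{p}^{2}/2)$ is positive on the ball $|z-p|\leq t_{p}$ and satisfies $\cL u_{p}<0$ on the part of $\cC$ over this ball. On $\Sigma$ it is less than $w$ near $p$ and greater than $w$ on the boundary sphere. Finitely many of the sets $\{u_{p}<w\}$ cover $\Sigma$.

Let $u$ be a regularized minimum of the corresponding functions, each taken on its own ball. If the regularization parameter is small, $u$ is smooth and positive near $\Sigma$. By concavity, $\cL u$ is at most a convex combination of the $\cL u_{p}$, up to an error which tends to zero with the parameter. So we may assume that $\cL u<0$ on $\cC$.

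We now modify $u$ by a function in $\mathcal I$. At $p\in\Sigma$, the operator $\cL$ depends linearly on $A=\sum V_{i}\otimes\ov V_{i}$, and $A$ ranges over a compact convex set. If $V\in\cC_{p}$, then $\cL(u-\sigma)=\cL u$ for all $\sigma\in\mathcal I$. If $V\notin\cC_{p}$, then $\inf_{\sigma\in\mathcal I}\cL(u-\sigma)=-\infty$. The minimax theorem yields $\sigma_{p}\in\mathcal I$ with $\cL(u-\sigma_{p})<0$ for all systems at $p$, and hence for all systems at nearby points.

Choose finitely many such functions $\sigma_{j}$ and a subordinate partition of unity $\chi_{j}$ near $\Sigma$. Set $\sigma=\sum\chi_{j}\sigma_{j}+C\sum\sigma_{j}^{2}$. For every system at a point of $\Sigma$,
\begin{align*}
\cL\sigma&=\sum_{j}\chi_{j}\cL\sigma_{j}
+\sum_{i,j}\Bigl(2\Re\bigl(\ov D_{i}\chi_{j}\,D_{i}\sigma_{j}\bigr)+2C|D_{i}\sigma_{j}|^{2}\Bigr)\\
&\geq\sum_{j}\chi_{j}\cL\sigma_{j}-O(1/C).
\end{align*}
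For large $C$ the function $u-\sigma$ shows that $\Sigma$ is good, a contradiction.
\end{proof}

\section{The approximate leaves}\label{S:leaves}

Call $p_{0}\in\Sigma$ a \emph{peak point} if there is a $C^{2}$-function $\phi$ near $p_{0}$ such that $\phi|_{\Sigma}$ has a local maximum at $p_{0}$ and $\Delta\phi>0$ on $\cC_{p_{0}}$. A maximum point of $|z|^{2}$ on $\Sigma$ is an example. We may replace $\phi$ by its second order Taylor polynomial minus a small multiple of $|z-p_{0}|^{2}$. So we can always assume that $\phi$ is smooth and that, on a small closed ball $B$ about $p_{0}$,
\begin{align}\label{E:peak}
\phi(p_{0})=0,\qquad\phi<0\ \text{on}\ \Sigma\cap B\setminus\{p_{0}\},\qquad
\Delta\phi>0\ \text{on $\cC$ over $B$}.
\end{align}
Below, the operators $D_{i}$, $\ov D_{i}$ and $\Delta$ act on a family indexed by $p$ through the substitution $p+\sum\lambda_{i}V_{i}$ in the index.

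\begin{proposition}\label{P:leaves}
Let $k\geq1$ be an integer. There are a peak point $p_{0}$, a neighborhood $U$ of $p_{0}$, an integer $d\geq0$ and holomorphic maps $\gamma_{p},\zeta_{p}:\C^{d}\to\C^{n}$, smooth in $p\in U$, with $\gamma_{p}(0)=p$ and $\zeta_{p}(0)=\partial\rho(p)$, such that the following hold uniformly for $p\in\Sigma\cap U$ and small $e\in\C^{d}$:
\begin{enumerate}
\item[(i)] $\rho(\gamma_{p}(e))=O(|e|^{k})$ and $\zeta_{p}(e)=K\,\partial\rho(\gamma_{p}(e))+O(|e|^{k})$, where $K=K(p,e)$ is smooth and positive,
\item[(ii)] $\gamma(e)$ and $\mu\zeta(e)$ are flat for each system in $\cC_{p}$,
\item[(iii)] for each system in $\cC_{p}$ there are bounded $Y_{i}\in\C^{d}$ such that $D_{i}\gamma$ and $D_{i}(\mu\zeta)$ are $O(|e|^{k})$ when $e$ is replaced by $e+\sum\lambda_{i}Y_{i}$.
\end{enumerate}
\end{proposition}

The maps $\gamma_{p}$ will be restrictions of suitable charts. Split the variables as $y=(y',y'')\in\C^{\nu}\times\C^{n-\nu}$. Give those in $y'$ rational weights $1=\omega_{1}\geq\dots\geq\omega_{\nu}$, and give those in $y''$ a common rational weight $\epsilon\in(0,\omega_{\nu})$. As usual, $\ov y_{j}$ has the weight of $y_{j}$, and $\partial/\partial y_{j}$ has the opposite weight. By a \emph{negative field} we mean a holomorphic polynomial vector field which is homogeneous of negative weight. Its flow is polynomial.

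An \emph{adapted family} on an open set $U$ containing a peak point consists of such weights and of holomorphic polynomial maps $\Gamma_{p}:\C^{n}\to\C^{n}$, smooth in $p\in U$, with $\Gamma_{p}(0)=p$ and $d\Gamma_{p}(0)$ invertible. For $p\in\Sigma\cap U$ we require:
\begin{enumerate}
\item[(a)] the coefficients of $\Gamma$ are flat for each system in $\cC_{p}$,
\item[(b)] the Taylor series of $\rho\circ\Gamma_{p}$ has no terms of weight less than $1$,
\item[(c)] if $P_{p}$ denotes its part of weight $1$, then no non-zero negative field on $\C^{\nu}$ annihilates $P_{p}(y',0)$.
\end{enumerate}

Let $\xi$ be a negative field on $\C^{n}$ with $\xi P_{p}=0$. Its $y''$-component $\xi''$ has weight less than $\epsilon$, so it is constant. If $\xi''=0$, then (c), applied to the terms of lowest degree in $y''$, gives $\xi=0$. Therefore
\begin{align}\label{E:kernel}
\text{every non-zero negative field annihilating $P_{p}$ has weight $-\epsilon$,}
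\end{align}
and $\xi\mapsto\xi''$ is injective on the vector space $\fk_{p}$ of these fields. The dimension of $\fk_{p}$ is upper semicontinuous on $\Sigma\cap U$. This space takes over the role of the null space of the Levi form.

The proof of Proposition \ref{P:leaves} rests on three lemmas about an adapted family.

\begin{lemma}\label{L:model}
Let $p\in\Sigma\cap U$. Then $P_{p}$ is plurisubharmonic. Moreover, $\Delta[\mu P(y(\lambda))]\geq0$ for each system in $\cC_{p}$ and each flat map $y(\lambda)$ into $\C^{n}$.
\end{lemma}

\begin{proof}
Let $t\cdot y$ denote the weighted dilation by $t>0$. The map $W=\Gamma(t\cdot y(\lambda))$ is flat, and $X_{i}=D_{i}W$ tends to $V_{i}$ as $t\to0$. The Taylor coefficients of $\rho\circ\Gamma$ of weight less than $1$ vanish on $\Sigma$. Hence the value of $t^{-1}\rho(W)$ at $\lambda=0$, and its derivatives $D_{i}$ and $\Delta$, converge to those of $P(y(\lambda))$. In particular $\rho(W)$ and $X_{i}\rho$ are $O(t)$.

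Sum \eqref{E:Taylor} over the $X_{i}$, discard $L\geq0$, divide by $t$ and let $t\to0$. By \eqref{E:chain} the result is $\Delta[\mu P(y(\lambda))]\geq0$. The same argument with all $V_{i}=0$ shows that $P_{p}$ is plurisubharmonic.
\end{proof}

\begin{lemma}\label{L:peak}
There is a peak point in $U$ near which $\dim\fk_{p}$ is constant on $\Sigma$.
\end{lemma}

\begin{proof}
Choose $p_{0}$ among the peak points in $U$ so that $d=\dim\fk_{p_{0}}$ is least. Let $\phi$ and $B\subset U$ be as in \eqref{E:peak}. If the claim fails at $p_{0}$, there is $p^{*}\in\Sigma\cap B$ such that $\dim\fk_{p^{*}}<d$ and $\phi(p^{*})>\phi$ on $\Sigma\cap bB$. Let $F\subset\C^{n-\nu}$ be a complement of $\{\xi'':\xi\in\fk_{p^{*}}\}$.

Consider the maps
\begin{align*}
g(y,s)=y+\sum_{j\geq1}s^{j}c_{j}(y),\qquad y\in\C^{n},\ s\in\C,
\end{align*}
where $c_{j}$ is a negative field of weight $-j\epsilon$ and $c_{1}''\in F$. Through $(c_{1},c_{2},\dots)$ they form a finite dimensional vector space $G$. Give it a Hermitian norm in which the different $c_{j}$ are orthogonal. Set
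\begin{align*}
J(p,g)=\int\max\{P_{p}(g(y,s)),0\}^{4},
\end{align*}
the integral being over the unit polydisc in $\C^{n+1}$. This function is of class $C^{3}$, and its derivatives grow polynomially in $g$. For $p\in\Sigma$, the polynomial $P_{p}\circ g$ is plurisubharmonic and vanishes at $0$, so its mean is non-negative. Hence
\begin{align}\label{E:J}
J(p,g)\geq c\|P_{p}\circ g\|^{4}>0
\end{align}
for a fixed norm on polynomials of the relevant degree.

Take a system in $\cC_{p}$, a flat $G$-valued function $g(\lambda)$ and a complex linear function $l(\lambda)$. Give $s$ the weight $\epsilon$. Inside the integrand, multiply each variable of weight $\omega$ by $e^{\omega l}$. By homogeneity and rotation invariance this multiplies $J$ by $|e^{l}|^{4}$. So Lemma \ref{L:model} gives $\Delta(|e^{l}|^{4}\mu^{4}J)\geq0$ for all $l$, that is, $\Delta\log(\mu^{4}J)\geq0$. Since $\Delta\log\mu$ is bounded, there is $C$ such that
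\begin{align*}
u=e^{C|p|^{2}}J(p,g)+\tau|g|^{2},\qquad0<\tau\leq1,
\end{align*}
satisfies $\Delta u\geq0$ along every flat $g(\lambda)$. Minimizing over the vectors $D_{i}g$, we obtain for fixed $g$
\begin{align}\label{E:Schur}
\Delta u\geq\sum_{i}|\ov\partial_{g}D_{i}u|^{2}_{u},
\end{align}
where the norm is taken with respect to the complex Hessian of $u$ in $g$.

Set $\psi_{\tau}(p)=-\log\int_{G}e^{-u}$, and let $\mathbb E$ be the mean with respect to $e^{-u}$. Then
\begin{align*}
\Delta\psi_{\tau}=\mathbb E\,\Delta u-\sum_{i}\mathbb E\,|D_{i}u-\mathbb E\,D_{i}u|^{2}.
\end{align*}
The function $f=D_{i}u-\mathbb E\,D_{i}u$ has mean zero and is invariant under the rotations $c_{j}\mapsto e^{\sqrt{-1}j\theta}c_{j}$. It is therefore orthogonal to the holomorphic functions in $L^{2}(e^{-u})$. For such $f$, H\"ormander's estimate \cite{Hor} states that $\mathbb E|f|^{2}\leq\mathbb E|\ov\partial_{g}f|_{u}^{2}$. Together with \eqref{E:Schur} this gives $\Delta\psi_{\tau}\geq0$ on $\cC$.

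Now let $\tau$ decrease to $0$. If $\dim\fk_{p}\geq d$, there is a non-zero $\xi\in\fk_{p}$ with $\xi''\in F$. The transformation $g\mapsto\exp(s\xi)\circ g$ of $G$ preserves $J(p,\cdot)$. It adds $\xi$ to $c_{1}$, and to each $c_{j}$ a polynomial in $c_{1},\dots,c_{j-1}$. Thus it preserves volume, and its iterates move a thin slab to infinitely many disjoint ones. Consequently $\psi_{\tau}(p)\to-\infty$. By Dini's theorem this is uniform on the compact set $\{p\in\Sigma\cap B:\dim\fk_{p}\geq d\}$.

At $p^{*}$, let $c_{j}$ be the first non-zero coefficient of $g$. The coefficient of $s^{j}$ in $P_{p^{*}}\circ g$ is $c_{j}P_{p^{*}}$. It is non-zero by \eqref{E:kernel} and the choice of $F$. By compactness, $\|P_{p^{*}}(g(y,ts))\|\geq ct$ for $|g|=1$ and $t\geq1$. In view of \eqref{E:J}, $J(p^{*},g)$ grows at least like a positive power of $|g|$. So $\psi_{\tau}(p^{*})$ stays bounded.

Finally, $\psi_{\tau}\leq\psi_{1}$. Hence, for a small fixed $t>0$ and then for small $\tau$, the maximum of $\phi+t\psi_{\tau}$ on $\Sigma\cap B$ is attained in the interior of $B$, at a point where $\dim\fk_{p}<d$. That point is a peak point, contrary to the choice of $d$.
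\end{proof}

\begin{lemma}\label{L:flat}
Let $\xi_{p}$ be a smooth family of fields of weight $-\epsilon$ with $\xi_{p}\in\fk_{p}$ for $p\in\Sigma$. Then $\ov D_{i}\xi$ and $\Delta\xi$ belong to $\fk_{p}$ for each system in $\cC_{p}$.
\end{lemma}

\begin{proof}
Write $\widehat P=\mu P$. By Lemma \ref{L:model}, at each $y$ and for all $Y_{i}\in\C^{n}$,
\begin{align*}
\Delta\widehat P+2\Re\sum Y_{i}\ov D_{i}\widehat P+\sum H_{P_{p}}(Y_{i})\geq0.
\end{align*}
Since $H_{P_{p}}(\xi_{p})=0$, this forces $\xi_{p}\ov D_{i}\widehat P=0$. Applying $\ov D_{i}$ to the identity $\xi\widehat P=0$, valid on $\Sigma$, we get $(\ov D_{i}\xi)P_{p}=0$.

Next, choose the holomorphic family $\tilde\xi=\xi_{p}+\sum\lambda_{i}D_{i}\xi$. For fixed $y$ and $s\in\C$ set
\begin{align*}
f(s)=\Delta\bigl[\widehat P(\exp(s\tilde\xi)y)\bigr]\geq0.
\end{align*}
We shall use the lemma only for families which are normalized so that the first assertion gives $\ov D_{i}\xi=0$, and the assertion about $\Delta\xi$ is to be understood under this additional hypothesis. Then $\xi-\tilde\xi$ vanishes to second order at $\lambda=0$. As $\xi\widehat P=0$ on $\Sigma$, it follows that
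\begin{align*}
\frac{\partial f}{\partial s}=\Delta\bigl[(\tilde\xi\widehat P)(\exp(s\tilde\xi)y)\bigr]
=-\bigl((\Delta\xi)P_{p}\bigr)(\exp(s\xi_{p})y).
\end{align*}
The right hand side is holomorphic in $s$, because $\ov\xi_{p}$ commutes with $\Delta\xi$ and annihilates $P_{p}$. So $f$ is a non-negative harmonic function on $\C$. It is constant, and therefore $(\Delta\xi)P_{p}=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:leaves}]
At some peak point let $N_{0}$ be the value of $N$, and let $E_{2},\dots,E_{n}$ be a basis of the complex tangent space. On a neighborhood where $\Re N_{0}\rho>0$, the maps
\begin{align*}
\Gamma_{p}(y)=p+y_{1}N_{0}+\sum_{j\geq2}y_{j}\Bigl(E_{j}-\frac{E_{j}\rho(p)}{N_{0}\rho(p)}N_{0}\Bigr)
\end{align*}
form an adapted family with $\nu=1$ and $\epsilon=1/2$. Here (a) follows from \eqref{E:flat}.

\medskip
\emph{Lowering $\epsilon$.} Given an adapted family, pass to a small neighborhood of the peak point of Lemma \ref{L:peak}, where $\dim\fk_{p}=d$. After renumbering the variables $y''$, the last $d$ components of $\xi''$ are coordinates on $\fk_{p}$. Let $\xi_{p}^{1},\dots,\xi_{p}^{d}$ be the dual basis. It solves an injective linear system with coefficients smooth in $p$, so it extends smoothly off $\Sigma$.

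The last $d$ components of $\ov D_{i}\xi^{j}$ and $\Delta\xi^{j}$ vanish. So Lemma \ref{L:flat} gives first $\ov D_{i}\xi^{j}=0$, and then $\Delta\xi^{j}=0$. Hence
\begin{align*}
\Psi_{p}(y)=\exp\Bigl(\sum_{j=1}^{d}y_{n-d+j}\,\xi_{p}^{j}\Bigr)(y_{1},\dots,y_{n-d},0)
\end{align*}
has flat coefficients. It commutes with the weighted dilations and has invertible differential at $0$, so it is a polynomial automorphism. For $p\in\Sigma$, the polynomial $P_{p}\circ\Psi_{p}$ does not depend on the last $d$ variables. No non-zero negative field on $\C^{n-d}$ annihilates it, since otherwise $\dim\fk_{p}>d$.

Replace $\Gamma_{p}$ by $\Gamma_{p}\circ\Psi_{p}$ and $\nu$ by $n-d$. Keep the weights of the first $n-d$ variables. Lower the weight of the last $d$ variables to the largest number below $\epsilon$ of the form $(1-b)/j$, where $j\geq1$ is an integer and $b<1$ is the weight of a monomial in the first $n-d$ variables. Monomials which had weight greater than $1$ still have weight at least $1$. So the new family is adapted.

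Repeat this step. The number $\nu$ does not decrease, so it is eventually constant. From then on $b$ ranges over a fixed finite set, and $\epsilon$ tends to $0$. We stop when $\epsilon\leq\omega_{\nu}/(2k+8)$, and set $d=n-\nu$ and $\gamma_{p}(e)=\Gamma_{p}(0,e)$. By (b), $\rho(\gamma_{p}(e))=O(|e|^{2k+8})$ for $p\in\Sigma$.

\medskip
\emph{Construction of $\zeta$.} Let $p\in\Sigma$, and take a system in $\cC_{p}$ or all $V_{i}=0$. For bounded $Y_{i}$, the map $W=\gamma(e+\sum\lambda_{i}Y_{i})$ is flat. The value of $\rho(W)$ and its derivatives $D_{i}$, $\Delta$ are $O(|e|^{2k+6})$. By \eqref{E:Taylor}, each $D_{i}W$ is then within $O(|e|^{2k+6})$ of a complex tangent vector at the nearest boundary point on which $L=O(|e|^{2k+6})$.

Put $Q=\partial\rho/N_{0}\rho$ and $\theta=\arg N_{0}\rho$. These functions do not change when $\partial\rho$ is multiplied by a positive function. Lemma \ref{L:conormal} and \eqref{E:chain} therefore show that
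\begin{align*}
\ov D_{i}(Q\circ W),\quad\Delta(Q\circ W),\quad\Delta(\theta\circ W)\quad\text{are}\quad O(|e|^{k+3}).
\end{align*}
Take first all $V_{i}=0$. We find that, for $p\in\Sigma$, the Taylor polynomials of degree $k$ of $Q\circ\gamma_{p}$ and $\theta\circ\gamma_{p}$ have the form $Q_{p}(e)$ and $\theta(p)+\Im h_{p}(e)$, with $Q_{p}$, $h_{p}$ holomorphic and $h_{p}(0)=0$. Define $Q_{p}$ and $h_{p}$ for all $p\in U$ by the holomorphic Taylor coefficients. Taking all $Y_{i}=0$, we see that $Q_{p}$ has flat coefficients and that $\Delta h=0$. The terms linear in $Y_{i}$ give $\ov D_{i}h=0$.

Now set
\begin{align*}
\zeta_{p}=N_{0}\rho(p)\exp(h_{p})\,Q_{p},\qquad
K=\frac{|N_{0}\rho(p)\exp(h_{p})|}{|N_{0}\rho\circ\gamma_{p}|}.
\end{align*}
Then (ii) follows from \eqref{E:flat}. Also, $\zeta_{p}-K\,\partial\rho\circ\gamma_{p}$ vanishes to order $k+1$ at $e=0$ for $p\in\Sigma$, which gives (i).

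\medskip
\emph{Proof of (iii).} The holomorphic field $\xi=(d\Gamma_{p})^{-1}D_{i}\Gamma$ satisfies $\xi(\rho\circ\Gamma_{p})=D_{i}(\rho\circ\Gamma)$, and this has no terms of weight less than $1$. If the lowest homogeneous part of $\xi$ has negative weight, it must annihilate $P_{p}$. By \eqref{E:kernel}, all terms of $\xi$ have weight at least $-\epsilon$. Hence its $y'$-component is $O(|e|^{2k+7})$ at $(0,e)$.

Choose $Y_{i}=-\xi''(0,e)$, and replace $e$ by $e+\sum\lambda_{i}Y_{i}$. Then $D_{i}\gamma=O(|e|^{k})$ and $\ov D_{i}\gamma=0$. Modulo $O(|e|^{k})$ we thus have
\begin{align*}
D_{i}(\mu\zeta)\equiv D_{i}(\mu K)\,\partial\rho,\qquad
0=\ov D_{i}(\mu\zeta)\equiv\ov D_{i}(\mu K)\,\partial\rho.
\end{align*}
Since $\mu K$ is real, (iii) follows.
\end{proof}

\section{Proof of Theorem \ref{T:Main}}\label{S:proof}

We shall contradict Proposition \ref{P:mod} with a function which measures the distance from the approximate leaves to the boundary of a thin Stein neighborhood. The constants $c,C>0$ below do not depend on that neighborhood.

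Let $a=A-|z|^{2}$, with $A$ so large that $a>0$ on $b\Omega$. Since $\Delta a=-1$, we can fix $\beta\in(0,1)$ such that
\begin{align}\label{E:a}
\Delta(a\mu^{-\beta})\leq-1/2\quad\text{for all systems}.
\end{align}
Set $\kappa=1+\beta/2$ and $m_{0}=\kappa/(\kappa-1)$. Apply Proposition \ref{P:leaves} with $k>m_{0}+1$, and let $\phi$ and $B\subset U$ be as in \eqref{E:peak}. Define $m$ near $\Sigma\cap B$ by
\begin{align*}
\frac1m=\frac1{m_{0}+1}-C_{0}\phi,
\end{align*}
where $C_{0}>0$ is so large that $m<1/2$ on $\Sigma\cap bB$. Note that $m\leq m_{0}+1$ on $\Sigma\cap B$, and that $\Sigma'=\{p\in\Sigma\cap B:m(p)>m_{0}\}$ is a neighborhood of $p_{0}$ in $\Sigma$.

For $p\in\Sigma\cap B$, small $e\in\C^{d}$ and $q$ near $p$, put
\begin{align*}
v=q-\gamma_{p}(e),\quad x=\langle\zeta_{p}(e),v\rangle,\quad\Pi=|e|^{m(p)},\quad
R=(|v|^{2}+\Pi^{2})^{1/2}.
\end{align*}
For $p\in\Sigma\setminus B$ we allow only $e=0$, with $\gamma_{p}=p$, $\zeta_{p}=\partial\rho(p)$ and $\Pi=0$. With $g=\exp(-C_{1}|z|^{2})$, define
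\begin{align*}
S&=a(p)\bigl(|x|^{2}+\tau_{2}R^{2}\bigr)^{(1+\beta)/2}+\tau_{1}g(p)R^{1+\beta},\\
\Phi(p,e,q)&=2\Re x+S+\Pi.
\end{align*}
The positive constants $C_{1}$, $\tau_{1}$, $\tau_{2}$ will be chosen in this order.

By (i) of Proposition \ref{P:leaves}, $2\Re x\geq-C(|v|^{2}+|e|^{k})$ when $q\notin\Omega$. So there is $r_{0}>0$ such that, for $|e|,|q-p|\leq r_{0}$ and $q\notin\Omega$,
\begin{align}\label{E:positive}
\Phi\geq c\,(R^{1+\beta}+\Pi).
\end{align}
After decreasing $r_{0}$, the function $\Phi$ increases strictly as $q$ moves outwards along a normal to $b\Omega$.

\medskip

Let $\delta$ be small, and let $Z$ be as in Theorem \ref{T:Main}. Choose a smoothly bounded pseudoconvex open set $Z'\ssubset Z$ which contains the lift of $\ov\Omega$. For $z\in b\Omega$, lift the outward normal ray from $z$ to $Z$. It first leaves $Z'$ at a distance $t(z)\in(0,\delta]$, and $t$ is lower semicontinuous. Let $E$ be the set of points on these rays whose distance from $z$ lies in $[t(z),2\delta]$. Then $E$ is compact and disjoint from $\ov\Omega$. For $p\in\Sigma$ set
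\begin{align*}
w(p)=\min\{\Phi(p,e,q):|e|\leq r_{0},\ q\in E,\ |q-p|\leq r_{0}\}.
\end{align*}

By \eqref{E:positive}, $0<w\leq C\delta$, and the minimizing $e$ and $q-p$ tend to $0$ uniformly with $\delta$. Where $m<1/2$, we have $\Phi(p,e,q)-\Phi(p,0,q)\geq|e|^{1/2}-C|e|$, so the minimizing $e$ is $0$. Thus the two definitions agree near $bB$, and $w$ is continuous.

\begin{lemma}\label{L:majorant}
If $\delta$ is small, then $w$ has at each $p\in\Sigma$ a majorant $w_{p}$ such that, on $\cC_{p}$,
\begin{align}\label{E:majorant}
\cL w_{p}\leq Cw^{\beta-1}|\nabla w_{p}|^{2}-c\,\mathbf 1_{\Sigma'}|\nabla w_{p}|^{\kappa}.
\end{align}
\end{lemma}

\begin{proof}
Let $(e,q)$ be a minimizer at $p$, and take a system in $\cC_{p}$. We shall let $e$ and $v$ vary holomorphically with $\lambda$. The derivatives $D_{i}e$ and $D_{i}v$ chosen below are the values at $V_{i}$ of complex linear maps which do not depend on the system. So these variations come from holomorphic functions of the base point near $p$, and one majorant will serve for all of $\cC_{p}$.

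\medskip
\emph{The variation of $e$.} If $e=0$, keep it so. Otherwise multiply $e$ by $\exp l(\lambda)$, where the linear function $l$ is chosen so that $D_{i}\Pi=0$. Then $D_{i}e=O(|e|\log|e|)$, so $|D_{i}e|\leq1$ for small $\delta$. Applying $\Delta$ to $m^{-1}\log\Pi=\log|e|$ gives
\begin{align*}
\Delta\log\Pi=C_{0}m^{2}\Delta\phi\,\log|e|\leq c\log|e|.
\end{align*}
In both cases we have, for small $\delta$,
\begin{align}\label{E:Pi}
D_{i}\Pi=0,\qquad\Delta\Pi\leq0,\qquad\Delta(\mu\Pi)\leq-\Pi.
\end{align}
Along this variation $\gamma$ and $\mu\zeta$ are flat and have bounded derivatives.

\medskip
\emph{The variation of $v$.} Put $\bn=\ov\zeta/|\zeta|^{2}$ at $\lambda=0$, and $h=(\mu g)^{2/(1+\beta)}$. For $t_{i}\in\C$, replace $v$ by $v+\sum\lambda_{i}Y_{i}$, where
\begin{align*}
Y_{i}=-(D_{i}\log h)(v-x\bn)+\bigl(t_{i}-\langle D_{i}(\mu\zeta),v\rangle\bigr)\bn.
\end{align*}
Then $\mu x$ is flat and $D_{i}(\mu x)=t_{i}$. We estimate $\Delta(\mu S)$ from above. Since $S$ increases with $\Pi$, \eqref{E:Pi} allows us to treat $\Pi$ as a constant.

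Suppose first that all $t_{i}=0$. We have
\begin{align*}
\Delta(h|v|^{2})=h\Bigl(|v|^{2}\Delta\log h+\sum|Y_{i}+(D_{i}\log h)v|^{2}\Bigr).
\end{align*}
Here $\Delta\log h\leq C-C_{1}$, and the sum is at most $C|v|^{2}+C'|x|^{2}$, where only $C'$ depends on $C_{1}$. Fix $C_{1}$ large. Then $\Delta(hR^{2})\leq-cR^{2}+C(|x|^{2}+\Pi^{2})$. By concavity of the power $(1+\beta)/2$, and since $|x|+\Pi\leq CR$,
\begin{align*}
\Delta(\mu gR^{1+\beta})\leq-cR^{1+\beta}+C\bigl(|x|^{1+\beta}+\Pi^{1+\beta}\bigr).
\end{align*}

The first summand of $\mu S$ equals $a\mu^{-\beta}(|\mu x|^{2}+\tau_{2}\mu^{2}R^{2})^{(1+\beta)/2}$. The derivatives $D_{i}$, $\ov D_{i}$, $\Delta$ of $\mu x$ vanish, and those of $\mu^{2}R^{2}$ are $O(R^{2})$. By \eqref{E:a}, $\Delta$ of this summand is at most
\begin{align*}
-\tfrac12|x|^{1+\beta}+C\tau_{2}^{(1+\beta)/2}R^{1+\beta}.
\end{align*}
Fix $\tau_{1}$ small, and then $\tau_{2}$ small. We obtain $\Delta(\mu S)\leq-cR^{1+\beta}+C\Pi^{1+\beta}$.

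The function $S$ is smooth and homogeneous of degree $1+\beta$ in $(v,\Pi)\neq0$. So a general $t=(t_{i})$ changes $\Delta(\mu S)$ by $O(R^{\beta}|t|+R^{\beta-1}|t|^{2})$. With \eqref{E:Pi}, it follows for small $\delta$ that
\begin{align}
\Delta(\mu\Phi)&\leq-c\,(R^{1+\beta}+\Pi)+CR^{\beta-1}|t|^{2},\label{E:second}\\
D_{i}(\mu\Phi)&=t_{i}\bigl(1+O(R^{\beta})\bigr)+O(R^{1+\beta}+\Pi).\label{E:first}
\end{align}

\medskip
\emph{The use of pseudoconvexity.} As $\Phi$ increases along normals, the minimizer $q$ is the first exit point on its ray. Identify a neighborhood of $q$ with a neighborhood of the corresponding point of $bZ'$, and let $r'$ define $Z'$ there. Lifts of rays depend continuously on the ray. So all points near $q$ with $r'\geq0$ belong to $E$. By minimality, $\partial_{q}\Phi$ is a positive multiple of $\partial r'$ at $q$.

Since $\langle\partial_{q}\Phi,\bn\rangle=1+O(R^{\beta})$, we can choose the $t_{i}$ so that the flat map $q(\lambda)=\gamma+v$ satisfies $\langle\partial_{q}\Phi,D_{i}q\rangle=0$. By \eqref{E:chain} and the pseudoconvexity of $Z'$,
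\begin{align*}
D_{i}(r'\circ q)=0,\qquad\Delta(r'\circ q)\geq0.
\end{align*}
Let $s$ be the smooth real function of the base point determined by $r'(q+s\bn)=0$ and $s(p)=0$. Then $D_{i}s=0$ and $\Delta s\leq0$. Hence $w_{p}=\Phi(\cdot,e,q+s\bn)$ is a majorant of $w$, and
\begin{align*}
\nabla_{i}w_{p}=D_{i}(\mu\Phi),\qquad\cL w_{p}\leq\Delta(\mu\Phi).
\end{align*}

Use \eqref{E:first} to eliminate $t$ from \eqref{E:second}. The resulting term $R^{\beta-1}(R^{1+\beta}+\Pi)^{2}$ can be absorbed, because $\Pi\leq R$ and $R$ is small. As $w\leq CR$, we arrive at
\begin{align}\label{E:gain}
\cL w_{p}\leq-c\,(R^{1+\beta}+\Pi)+Cw^{\beta-1}|\nabla w_{p}|^{2}.
\end{align}

\medskip
\emph{The gain on $\Sigma'$.} Let $p\in\Sigma'$. Then $m>2$, so $\Phi$ is differentiable in $e$, and its $e$-derivatives vanish at the minimizer. The variation of $q$ does not contribute to $D_{i}(\mu\Phi)$ either. So we may compute $\nabla_{i}w_{p}$ by keeping $q$ fixed and varying $e$ as in (iii) of Proposition \ref{P:leaves}. The first derivatives of $v$ and $\mu x$ are then $O(|e|^{k})$, and those of $\Pi$ are $O(|e|^{m-1})$. Therefore
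\begin{align*}
|\nabla w_{p}|\leq C\bigl(R^{1+\beta}+|e|^{m-1}\bigr).
\end{align*}
Since $m>m_{0}$ means $(m-1)\kappa>m$, we get $|\nabla w_{p}|^{\kappa}\leq C(R^{1+\beta}+\Pi)$. Together with \eqref{E:gain}, this proves \eqref{E:majorant}.
\end{proof}

It remains to spread the gain from $\Sigma'$ over $\Sigma$. This is where minimality enters. Choose $c_{0}>0$ such that $\{\phi\geq-c_{0}\}\cap\Sigma\cap B\subset\Sigma'$, and let $\Sigma''=\{\phi>-c_{0}/2\}\cap\Sigma\cap B$. By \eqref{E:minimal} there is a smooth $u>0$ on $\C^{n}$ with $\cL u<0$ over $\Sigma\setminus\Sigma''$. There $\Delta((\mu u)^{1-\kappa})>0$.

Let $\chi=\max\{\phi+c_{0},0\}^{j}$ near $\Sigma\cap B$, and $\chi=0$ near the rest of $\Sigma$. Where $f=\phi+c_{0}>0$, the Cauchy--Schwarz inequality gives
\begin{align*}
\Delta(\mu^{1-\kappa}\chi)\geq f^{j-1}(j\Delta\phi-Cf),
\end{align*}
with $C$ independent of $j\geq3$. This is positive on $\cC$ for large $j$. Hence, for large $C_{2}$, the function $b=u^{1-\kappa}+C_{2}\chi$ satisfies $\Delta(\mu^{1-\kappa}b)>0$ on all of $\cC$. After a $C^{2}$-small approximation of $\chi$ we may assume that $b$ is smooth, while still $b=u^{1-\kappa}$ near $\Sigma\setminus\Sigma'$.

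Write $\hat b=\mu^{1-\kappa}b$. Since $\mu bw_{p}^{\kappa}=\hat b(\mu w_{p})^{\kappa}$,
\begin{align*}
\cL(bw_{p}^{\kappa})&=\kappa bw^{\kappa-1}\cL w_{p}+w^{\kappa-2}\mathcal Q,\\
\mathcal Q&=w^{2}\Delta\hat b+2\kappa w\Re\sum\ov D_{i}\hat b\,\nabla_{i}w_{p}
+\kappa(\kappa-1)b|\nabla w_{p}|^{2}.
\end{align*}
Over $\Sigma\setminus\Sigma'$ we have
\begin{align*}
\mathcal Q=(1-\kappa)u^{-\kappa}w^{2}\cL u
+\kappa(\kappa-1)u^{1-\kappa}\Bigl|\nabla w_{p}-\frac wu\nabla u\Bigr|^{2},
\end{align*}
which is positive definite in $(w,\nabla w_{p})$. So on all of $\cC$,
\begin{align*}
\mathcal Q\geq c\,(w^{2}+|\nabla w_{p}|^{2})-C\,\mathbf 1_{\Sigma'}\,w|\nabla w_{p}|.
\end{align*}
By Young's inequality,
\begin{align}\label{E:Q}
w^{\kappa-2}\mathcal Q\geq c\,\bigl(w^{\kappa}+w^{\kappa-2}|\nabla w_{p}|^{2}\bigr)
-C\,\mathbf 1_{\Sigma'}|\nabla w_{p}|^{\kappa}.
\end{align}

Now consider $\tilde w=w-\epsilon bw^{\kappa}$, where $0<\epsilon\leq1$. For small $\delta$ it is positive and has the majorants $\tilde w_{p}=w_{p}-\epsilon bw_{p}^{\kappa}$. Moreover,
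\begin{align*}
\cL\tilde w_{p}=(1-\epsilon\kappa bw^{\kappa-1})\cL w_{p}-\epsilon w^{\kappa-2}\mathcal Q,
\end{align*}
and the factor in parentheses lies in $[1/2,1]$. Fix $\epsilon$, independently of $\delta$, so that the last term of \eqref{E:majorant} absorbs the last term of \eqref{E:Q}. Then
\begin{align*}
\cL\tilde w_{p}\leq-c\epsilon w^{\kappa}
+\bigl(Cw^{\beta/2}-c\epsilon\bigr)w^{\kappa-2}|\nabla w_{p}|^{2}\quad\text{on }\cC_{p}.
\end{align*}
Since $w\leq C\delta$, this is negative for small $\delta$, which contradicts Proposition \ref{P:mod}. Hence $b\Omega$ is good, and Theorem \ref{T:Main} follows from Lemma \ref{L:criterion}.

\section{Proof of Corollary \ref{C:Main}}\label{S:cor}

Clearly (2) implies (1), and (4) implies (5). Cartan's Theorem B shows that (1) implies (3).

That (2) implies (4) is a standard argument. Extend $f\in A^{\infty}(\Omega)$ smoothly to $\C^{n}$. Then $\ov\partial f$ and its derivatives are $O(\epsilon^{j})$ on $\{r<\epsilon\}$ for every $j$. By \cite{Hor}, the equation $\ov\partial u_{\epsilon}=\ov\partial f$ has a solution there whose $L^{2}$-norm is $O(\epsilon^{j})$ for every $j$. Interior estimates for any given derivative on $\ov\Omega$ lose only a fixed power of $\epsilon$. Hence $f-u_{\epsilon}\to f$ in $C^{\infty}(\ov\Omega)$.

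\medskip

It remains to deduce (2) from either (3) or (5). We claim that in both cases, for each $a\notin\ov\Omega$, there are $f_{j}\in\cO(\ov\Omega)$ with
\begin{align}\label{E:Bezout}
\sum_{j=1}^{n}(z_{j}-a_{j})f_{j}=1.
\end{align}
Under (3) this follows from the Koszul complex. For (5) we use Kohn's theorem \cite{Koh}: every $\ov\partial$-closed $(0,q)$-form, $q\geq1$, which is smooth on $\ov\Omega$ has a $\ov\partial$-primitive smooth on $\ov\Omega$. With it, the Koszul complex solves \eqref{E:Bezout} in $A^{\infty}(\Omega)$, as in \cite{HS}. Approximate the solutions uniformly by functions in $\cO(\ov\Omega)$. The resulting sum has no zeros on $\ov\Omega$, and dividing by it proves the claim.

Let $B_{0}$ be an open ball containing $\ov\Omega$, and let $\delta>0$. A bounded solution of \eqref{E:Bezout} on some neighborhood yields, again by division, solutions on the same neighborhood for all points close to $a$. By compactness there is a connected neighborhood $U\subset B_{0}$ of $\ov\Omega$ on which \eqref{E:Bezout} is solvable for every $a\in\ov B_{0}$ at distance at least $\delta$ from $\ov\Omega$.

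The envelope of holomorphy $Z$ of $U$ is a Stein Riemann domain over $B_{0}$ with a section over $U$. The identities \eqref{E:Bezout} extend to $Z$, so the projection of $Z$ omits all these points $a$; compare \cite{HW}. Thus the hypothesis of Theorem \ref{T:Main} holds, and (2) follows.

\medskip

Finally, the defining function $r$ of Lemma \ref{L:criterion} has $\ell>0$ on all non-zero weak vectors. This condition involves three derivatives of $r$. By compactness it persists under $C^{3}$-small perturbations which define pseudoconvex domains. Lemma \ref{L:criterion} with $u=1$ then gives (2) for the perturbed domain.

\end{document}
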